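\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\av}{\frac1{2\pi}\int_0^{2\pi}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}

\title[Birkhoff coordinates for the good Boussinesq equation]
{Birkhoff coordinates for the good Boussinesq equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the good Boussinesq equation on the circle near an arbitrary
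linearly stable constant solution. We construct real analytic canonical
coordinates in which the equation becomes a system of rotations. A single map
works in all spaces $H^s\times H^{s-1}$, $s\ge-\frac12$, and only the norm with
$s=-\frac12$ has to be small. For $s<-\frac12$ such coordinates do not exist.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the good Boussinesq equation on the circle $\T=\R/2\pi\Z$ in the form
\begin{equation}\label{gb}
u_t=v_x,\qquad v_t=(cu-u_{xx}-u^2)_x,\qquad
\int_\T u\,dx=\int_\T v\,dx=0,
\end{equation}
where $c>-1$ is fixed. The function $w=u+\frac{1-c}2$ satisfies the usual
equation $w_{tt}-w_{xx}+w_{xxxx}+(w^2)_{xx}=0$, and other periods reduce to
$2\pi$ by scaling. The condition $c>-1$ says exactly that all linear
frequencies are real and non-zero. The system \eqref{gb} is Hamiltonian, with
\begin{gather}
H=\av\Big(\frac{v^2+u_x^2+cu^2}2-\frac{u^3}3\Big)dx,\notag\\
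\{F,G\}=\av\Big(\frac{\delta F}{\delta u}\pa\frac{\delta G}{\delta v}
+\frac{\delta F}{\delta v}\pa\frac{\delta G}{\delta u}\Big)dx.\label{br}
\end{gather}
It is also the Lax equation $L_t=\cA L-L\cA$, see \cite{Z74}, \cite{McK81}, where
\begin{equation}\label{lax}
L=\pa^3-\frac c4\pa+p\pa+\pa p+q,\quad
\cA=\sqrt3\Big(\pa^2+\frac u3\Big),\quad p=\frac u4,\quad q=\frac v{4\sqrt3}.
\end{equation}

Birkhoff coordinates are the Cartesian form of action-angle variables. They
are known for the Korteweg--de Vries equation \cite{KP03}, \cite{KMT05}, the
defocusing NLS equation \cite{GrK14} and the Benjamin--Ono equation
\cite{GeK21}, \cite{GKT21}. In each of these cases the Lax operator is
self-adjoint and has order at most two. The operator \eqref{lax} has neither
property. To our knowledge, the existence of Birkhoff coordinates for
\eqref{gb} has been open in every Sobolev space.

McKean \cite{McK81} studied the multiplier curve of $L$, the divisor and its
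motion on a torus for small $C^\infty$ coefficients. Badanin and Korotyaev
determined the asymptotics of the three-point Dirichlet spectrum \cite{BK19}
and solved inverse problems for $L$ near zero \cite{BK24a}, \cite{BK24b}. These
two papers parametrize the coefficients by spectral data; they do not
construct canonical coordinates that linearize the flow. Kishimoto \cite{Ki13}
proved local well-posedness for $u\in H^s$, $s\ge-\frac12$, and ill-posedness
for $s<-\frac12$. Recently Chen and Shan \cite{CS26} obtained global
well-posedness for small data at $s=-\frac12$, and Harrop-Griffiths \cite{H26}
obtained a priori bounds for $-\frac12\le s<2$ in his work on the long wave
limit. Large solutions may blow up \cite{KL78}.

Let $u_n,v_n$ be the Fourier coefficients of $\vp=(u,v)$. For
$n\in\Z_0=\Z\setminus\{0\}$ put
\begin{gather}
\kappa_n=\sign(n)\sqrt{n^2+c},\qquad \omega_n^o=n\kappa_n>0,\notag\\
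a_n=\frac{v_n+\kappa_nu_n}{\sqrt{2\omega_n^o}},\qquad
b_n=\frac{v_{-n}+\kappa_nu_{-n}}{\sqrt{2\omega_n^o}}.\label{ab}
\end{gather}
We identify $\vp$ with the sequence $(a_n,b_n)_{n\in\Z_0}$. The complex space
$H^s\times H^{s-1}$ of pairs with zero mean then becomes the space $\cH^s$
with the norm
$$
\|\vp\|_s^2=\sum_{n\in\Z_0}|n|^{2s}\big(|a_n|^2+|b_n|^2\big).
$$
Real pairs form the subspace $\cH^s_\R=\{b_n=\bar a_n\}$. We have
$\{a_n,b_m\}=i\delta_{nm}$, and the symplectic form is
$\Omega=-i\sum da_n\wedge db_n$. The quadratic part of $H$ is
$\sum\omega_n^oa_nb_n$. Let $\cB_r$ be the ball $\|\vp\|_{-1/2}<r$ in
$\cH^{-1/2}$. Our main result is the following.

\begin{theorem}\label{T1}
Let $c>-1$. There exist $r>0$, a neighborhood $\cU$ of zero in $\cH^{-1/2}$
and a biholomorphic map $\Phi=(\zeta_n^+,\zeta_n^-)_{n\in\Z_0}:\cU\to\cB_r$
with the following properties. It takes the real points onto the real points,
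$\Phi(0)=0$, $d\Phi(0)=\mathrm{id}$, and:

i) For each $s\ge-\frac12$ the map $\Phi:\cU\cap\cH^s\to\cB_r\cap\cH^s$ is
biholomorphic in the topology of $\cH^s$, and
$C_s^{-1}\|\vp\|_s\le\|\Phi(\vp)\|_s\le C_s\|\vp\|_s$.

ii) The map $\Phi$ preserves $\Omega$ on $\cU\cap\cH^0$, and everywhere on $\cU$
$$
\{\zeta_n^+,\zeta_m^-\}=i\delta_{nm},\qquad
\{\zeta_n^+,\zeta_m^+\}=\{\zeta_n^-,\zeta_m^-\}=0.
$$

iii) On $\cB_r\cap\cH^1_\R$ the Hamiltonian $H\circ\Phi^{-1}$ depends only on
the actions $I_n=\zeta_n^+\zeta_n^-$.
\end{theorem}

The next theorem describes the flow in these coordinates.

\begin{theorem}\label{T2}
There are holomorphic functions $\omega_n$ on $\cB_r$ with
$\omega_n(0)=\omega_n^o$, which at real points are real and depend only on the
actions, such that for each $s\ge-\frac12$ the formula
\begin{equation}\label{flow}
\zeta_n^\pm(S_t\vp)=e^{\pm it\omega_n(\Phi(\vp))}\zeta_n^\pm(\vp),
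\qquad t\in\R,
\end{equation}
defines a continuous flow on $\cU\cap\cH^s_\R$. It is the unique continuous
extension of the flow of \eqref{gb} from smooth data. Moreover:

i) Each orbit is an almost periodic function $\R\to\cH^s$. The points with
finitely many non-zero actions are smooth and dense, and their orbits are
quasi-periodic.

ii) For all $t\in\R$ we have $\|S_t\vp\|_s\le C_s\|\vp\|_s$ and
$$
\Big(\sum_{n\in\Z_0}|n|^{2s+\frac12}
\big(|a_n(S_t\vp)|-|a_n(\vp)|\big)^2\Big)^{1/2}
\le C_s\|\vp\|_{-1/2}\|\vp\|_s.
$$
\end{theorem}

The exponent $-\frac12$ cannot be lowered.

\begin{theorem}\label{T3}
Let $s<-\frac12$. There are real trigonometric polynomials $\vp_N\in\cU$ such
that $\|\vp_N\|_s\to0$ and $\inf_N\sup_t\|S_t\vp_N\|_s>0$. Consequently, no
homeomorphism between neighborhoods of zero in $\cH_\R^s$ that fixes zero has
components whose moduli are constant along smooth solutions.
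\end{theorem}

\noindent{\bf Remark.}
1) The neighborhood $\cU$ does not depend on $s$, so the data may have
arbitrarily large energy. Some restriction on the data is forced by blow-up.
We do not determine the largest possible domain.

2) Global existence for small data is not new, see \cite{CS26}, and for small
$C^\infty$ data the motion on tori goes back to \cite{McK81}. The instability
in Theorem~\ref{T3} comes from the interaction of two high modes with a low
one, as in \cite{Ki13}.

3) The main tool is the form of Birkhoff's method \cite{B08} used in
\cite{BK19}, adapted to periodic conditions. For Hill's operator, reductions to
$2\times2$ matrices in Fourier space were developed in \cite{KM01},
\cite{DM06}.

4) The plan of first finding non-canonical coordinates with commuting squared
moduli, and then correcting them, is due to Kuksin and Perelman \cite{KuP10};
see also \cite{BM16}, \cite{BS20}. Their theorem assumes a non-negative Sobolev
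index and majorant estimates. We use instead the classical Liouville--Arnold
construction, with bounds that are uniform in the dimension.

\medskip

Section~\ref{S2} outlines the argument. In Section~\ref{S3} we factorize the
Floquet solutions, and in Section~\ref{S4} we obtain preliminary coordinates
from this factorization. Their Poisson brackets and time derivatives are
studied in Section~\ref{S5}. Theorem~\ref{T1} is proved in Section~\ref{S6},
and Theorems~\ref{T2} and~\ref{T3} in Section~\ref{S7}.

\section{Sketch of proofs}\label{S2}

\subsection{Factorization formula}
In \cite{BK19} a fundamental matrix of the equation $Ly=\lambda y$ is written
at high energy as a product of controlled factors and a diagonal exponential.
The unknown factor is found from a contracting integral equation. One of the
three solutions is exponentially separated from the other two. It is split
off, and a determinant of order three reduces to one of order two.

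We apply this idea near the points $\lambda_n$ where two unperturbed
multipliers collide. We impose periodic conditions on the unknown factor and
leave the exponent of the colliding pair undiagonalized:
$$
Y(x)=W(x)e^{xK(\lambda)}.
$$
Here $Y$ is a row of two solutions, $W$ is periodic or antiperiodic, and $K$ is
a $2\times2$ matrix. Since the third solution is separated, the equation for
$W$ is a contraction for all $n$, even for $\vp\in\cH^{-1/2}$.

\subsection{Construction of the coordinates}
There are three steps.

{\it Step 1.} The discriminant of $K(\lambda)$ has one critical point near
$\lambda_n$. At this point, in a suitable basis, the traceless part of $K$ is
off-diagonal. Its two entries, rescaled, are called $z_n^\pm$. The product
$J_n=z_n^+z_n^-$ is a spectral invariant, and $\vp\mapsto z$ is a local
diffeomorphism.

{\it Step 2.} The functions $J_n$ commute. Their Hamiltonian vector fields are
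combinations of the rotations of the $z_n^\pm$. The matrix of coefficients is
close to the identity in the norm of the row sums.

{\it Step 3.} Averaging over the rotations gives bounded functions
$\gamma_n,\psi_n$ such that $\zeta_n^\pm=z_n^\pm e^{\gamma_n\pm i\psi_n}$ are
canonical. Bounded multipliers preserve all spaces $\cH^s$ at once.

\medskip

Below $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, where $C$ depends only on
$c$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. We write $\jb k=1+|k|$. We
often use the fact that a locally bounded map into $\cH^s$ with holomorphic
components is holomorphic \cite[Appendix~A]{PT87}.

\section{Birkhoff's method with periodic conditions}\label{S3}

\subsection{Weighted norms}
Splitting the sum at $|k|=|m|/2$ we obtain
\begin{equation}\label{sum}
\sum_{k\in\Z}\jb k^{-5/4}\jb{k-m}^{-1}\lesssim\jb m^{-1}.
\end{equation}
For $n\in\Z_0$ define an equivalent norm on $\cH^{-1/2}$ by
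$$
|\vp|_n^2=\sum_{k\in\Z_0}\big(|a_k|^2+|b_k|^2\big)
\Big(\frac1{\jb k}+\frac1{\jb{k-n}}+\frac1{\jb{k+n}}\Big).
$$
The inequality $\jb k\le\jb{k\pm n}\jb n$ and \eqref{sum} give
\begin{equation}\label{norms}
|\vp|_n\lesssim|n|^{1/2}\|\vp\|_{-1/2},\quad |\vp|_n\lesssim\|\vp\|_0,\quad
\sum_n|n|^{-5/4}|\vp|_n^2\lesssim\|\vp\|_{-1/2}^2.
\end{equation}
Put $U_0=0$ and $U_k=|u_k|+|v_k|/|k|$, so that $U_k\lesssim|a_k|+|b_{-k}|$.

Fix $n\in\Z_0$ and let
$$
P(\xi)=\xi^3-\frac c4\xi,\qquad \eta=\eta_n=\frac{\kappa_n}{2\sqrt3},\qquad
\lambda_n=-2\eta\Big(\eta^2+\frac{n^2}4\Big).
$$
The roots of $P-\lambda_n$ are $\eta\pm\frac{in}2$ and $-2\eta$. Hence
\begin{gather}
P_\pm:=P'\Big(\eta\pm\frac{in}2\Big)
=-\frac{n^2}2\pm i\frac{\sqrt3}2\omega_n^o,\label{Ppm}\\
D_j:=\lambda_n-P(\eta+ij)=\Big(j^2-\frac{n^2}4\Big)(3\eta+ij).\notag
\end{gather}
The last factor comes from the third root. It is large because
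$|\eta|\asymp|n|$. For $j$ in the set
$\Lambda=(\Z+\frac n2)\setminus\{\pm\frac n2\}$ put
$$
\ell_j=|n|+|j|,\qquad g_j=\frac1{\jb{j-n/2}}+\frac1{\jb{j+n/2}},\qquad
d_j=\frac{\ell_j^2}{g_j}.
$$
Then $|D_j|\asymp d_j\ge\ell_j^2/2$.

\begin{lemma}\label{Lsums}
Let $\vp\in\cH^{-1/2}$. Then
$$
\sum_{j\in\Lambda}\frac{\ell_j^2U_{\pm j\pm n/2}^2}{d_j}\lesssim|\vp|_n^2,
\qquad
\sum_{j,k\in\Lambda}\frac{(\ell_j+\ell_k)^2U_{j-k}^2}{d_jd_k}
\lesssim|n|^{-7/4}|\vp|_n^2,
$$
where the signs in the first sum are arbitrary.
\end{lemma}

\begin{proof}
The first estimate holds because $\ell_j^2/d_j=g_j$. A term of the second sum
is at most $2U_{j-k}^2g_jg_k(\ell_j^{-2}+\ell_k^{-2})$. For both signs we have
$\ell_j^{-2}\lesssim|n|^{-7/4}\jb{j\pm n/2}^{-1/4}$. So \eqref{sum} gives
$$
\sum_jg_jg_{j-m}\ell_j^{-2}\lesssim|n|^{-7/4}
\Big(\frac1{\jb m}+\frac1{\jb{m-n}}+\frac1{\jb{m+n}}\Big).
$$
The terms with $\ell_k^{-2}$ are treated in the same way. It remains to sum
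over $m=j-k$.
\end{proof}

\subsection{Factorization theorem}
Let $\lambda=\lambda_n+n^2\mu$, $e_+=(1,0)$ and $e_-=(0,1)$. We look for a row
of two solutions of $LY=\lambda Y$ in the form
\begin{equation}\label{fact}
Y(x)=W(x)e^{xK},\qquad W(x)=\sum_{j\in\Z+n/2}W_je^{ijx},\qquad
W_{\pm n/2}=e_\pm.
\end{equation}
In terms of the Fourier coefficients the equation reads
\begin{equation}\label{sys}
W_j\big(\lambda-P(K+ij)\big)=\sum_kW_kV_{jk}(K),\qquad j\in\Z+\frac n2,
\end{equation}
where $V_{jk}(K)=p_{j-k}\big(2K+i(j+k)\big)+q_{j-k}$. We use the operator norm
for matrices and put $\|W\|^2=\sum_{j\in\Lambda}d_j|W_j|^2$.

\begin{theorem}\label{Tfact}
There are positive numbers $\delta_1\le\min\{\frac14,\frac12\eta_1\}$,
$\delta_0$ and $\delta$, depending only on $c$, with the following property. If
\begin{equation}\label{dom}
|\mu|<\delta_0,\qquad |\vp|_n<R_n:=\delta|n|^{7/8},
\end{equation}
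then \eqref{fact}, \eqref{sys} has exactly one solution with
$\|K-\eta\|\le\delta_1$ and $\|W\|<\infty$. This solution is holomorphic in
$(\mu,\vp)$ and $\|W\|\lesssim|\vp|_n$. The matrix $K(\mu,0)$ is diagonal, and
\begin{equation}\label{asK}
\begin{aligned}
K(\mu,\vp)&=K(\mu,0)+O(|\vp|_n/|n|),\\
K(\mu,0)&=\eta+\mu\diag(n^2/P_+,\,n^2/P_-)+O(|\mu|^2).
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
Write $K=\eta+X$ and first treat $X$ as a parameter. Let $\|X\|<2\delta_1$ and
$|\mu|<\delta_1$. For $j\in\Lambda$ we have
$\lambda-P(K+ij)=D_j+O(\delta_1\ell_j^2)$. If $\delta_1$ is small, this matrix
has an inverse of norm $O(1/d_j)$. Moreover,
$$
\|V_{jk}(K)\|\lesssim(|n|+|j|+|k|)U_{j-k}.
$$
Thus the equations \eqref{sys} with $j\in\Lambda$ form a linear equation of the
second kind in the space with the norm $\|W\|$. By Lemma~\ref{Lsums}, its free
term is $O(|\vp|_n)$, and its operator has Hilbert--Schmidt norm
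$O(|n|^{-7/8}|\vp|_n)=O(\delta)$. For small $\delta$ it has a unique solution.
The solution is holomorphic in $(X,\mu,\vp)$ and satisfies
$\|W\|\lesssim|\vp|_n$.

Substitute it into the two remaining equations, $j=\pm n/2$:
\begin{multline}\label{res}
e_\pm\Big(n^2\mu-P_\pm X-3\big(\eta\pm\tfrac{in}2\big)X^2-X^3\Big)\\
=e_\mp V_{\pm n/2,\mp n/2}(K)+\sum_{k\in\Lambda}W_kV_{\pm n/2,k}(K).
\end{multline}
By Lemma~\ref{Lsums} the right side is
$O(|n||\vp|_n+|\vp|_n^2)=O(|n||\vp|_n)$. Since $|P_\pm|\asymp n^2$, we can write
\eqref{res} as
$$
X=\mu\diag(n^2/P_+,\,n^2/P_-)+F_0(X)+F_1(X,\mu,\vp).
$$
Here $F_0$ is a polynomial with bounded coefficients and terms of degrees two
and three only, and $F_1$ is holomorphic and is $O(|\vp|_n/|n|)$. Choose
$\delta_1$ small and then $\delta_0,\delta$ much smaller. By Cauchy's estimate
the right side is a contraction of the ball $\|X\|\le\delta_1$ with constant
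$\frac12$. For $\vp=0$ it preserves diagonal matrices. Its fixed point has all
the stated properties.
\end{proof}

\subsection{Symmetries and multipliers}
Let $\tau_y\vp=\vp(\cdot+y)$. For smooth $\vp$, the multipliers are the three
eigenvalues of the shift by $2\pi$ on the solutions of $Ly=\lambda y$. Their
product equals $1$.

\begin{lemma}\label{Lsym}
Assume \eqref{dom}.

i) We have $K(\mu,\tau_y\vp)=E_y^{-1}K(\mu,\vp)E_y$, where
$E_y=\diag(e^{-iny/2},e^{iny/2})$.

ii) If $\vp$ and $\mu$ are real, then $K=E\bar KE$, where
$E=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

iii) Let $\vp$ be smooth and let $\xi_1,\xi_2$ be the eigenvalues of $K$. Then
the entries of $Y$ are independent solutions, and the multipliers are
$$
(-1)^ne^{2\pi\xi_1},\qquad (-1)^ne^{2\pi\xi_2},\qquad e^{-2\pi(\xi_1+\xi_2)}.
$$
The third differs from the first two in modulus, and the multipliers determine
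the pair $\{\xi_1,\xi_2\}$.
\end{lemma}

\begin{proof}
The pairs $(W(\cdot+y)E_y,\,E_y^{-1}KE_y)$ and $(\bar WE,\,E\bar KE)$ solve
\eqref{fact}, \eqref{sys} for the shifted and the conjugate data,
respectively. Uniqueness gives i) and ii).

For smooth $\vp$ the distributional solution $Y$ is smooth, and
\begin{equation}\label{mon}
Y(x+2\pi)=(-1)^nY(x)e^{2\pi K}.
\end{equation}
The space of columns $h$ with $Yh\equiv0$ is invariant under $e^{2\pi K}$. It is
also invariant under $K$, which is a function of $e^{2\pi K}$ because
$\delta_1\le\frac14$. If it contained an eigenvector $h$ of $K$, then
$Wh\equiv0$, and so $e_\pm h=0$. Hence this space is trivial, and \eqref{mon}
gives the multipliers. The last claims follow from
$|\xi_{1,2}-\eta|\le\delta_1\le\min\{\frac14,\frac12|\eta|\}$.
\end{proof}

\section{Preliminary coordinates}\label{S4}

\subsection{Definition}
Put
$$
Q=K-\tfrac12\Tr K,\qquad
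\Delta(\mu,\vp)=\tfrac12\Tr Q^2=\tfrac14(\xi_1-\xi_2)^2.
$$
In this subsection a prime denotes $\pa/\pa\mu$. By \eqref{Ppm} and
\eqref{asK},
$$
Q(\mu,0)=\big(i\chi\mu+O(|\mu|^2)\big)\diag(1,-1),
\qquad \chi\in\R,\quad|\chi|\asymp1.
$$
Fix a small $\delta_2<\delta_0$ and then decrease $\delta$, both independently
of $n$. By Rouch\'e's theorem, $\Delta$ has no zeros on the circle
$|\mu|=\delta_2$, and $\Delta'$ has exactly one zero $\mu_*(\vp)$ inside it. The
function $\mu_*$ is holomorphic, and
$$
\mu_*,\quad Q(\mu_*),\quad Q'(\mu_*)-i\chi\diag(1,-1)
\quad\text{are}\quad O(|\vp|_n/|n|).
$$
So there is a unique matrix $G=1+O(|\vp|_n/|n|)$ with unit diagonal whose
columns are eigenvectors of $Q'(\mu_*)$. It is holomorphic in $\vp$.

Let $\wt Q=G^{-1}Q(\mu_*)G$. The matrix $G^{-1}Q'(\mu_*)G$ is diagonal,
traceless and non-zero, and $\Tr QQ'=\Delta'=0$ at $\mu_*$. Therefore $\wt Q$
has zero diagonal. Define
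$$
z_n^+=-\frac{4\sqrt3\,P_+}{\sqrt{2\omega_n^o}}\,\wt Q_{12},\qquad
z_n^-=-\frac{4\sqrt3\,P_-}{\sqrt{2\omega_n^o}}\,\wt Q_{21}.
$$
Then
\begin{equation}\label{J}
J_n:=z_n^+z_n^-=\frac{24|P_+|^2}{\omega_n^o}\,\Delta(\mu_*(\vp),\vp).
\end{equation}
Denote by $z_n^{(d)}$ the term of degree $d$ in the Taylor series of $z_n^+$.

\begin{lemma}\label{Lz}
The functions $z_n^\pm$ are holomorphic in the ball $|\vp|_n<R_n$ and satisfy
$|z_n^\pm|\lesssim|\vp|_n$ and $z_n^\pm(\tau_y\vp)=e^{\pm iny}z_n^\pm(\vp)$.
For real $\vp$ we have $z_n^-=\overline{z_n^+}$. Moreover, $z_n^{(1)}=a_n$ and
\begin{equation}\label{quad}
z_n^{(2)}=\frac{4\sqrt3}{\sqrt{2\omega_n^o}}\sum_{j\in\Lambda}
\frac{V_{n/2,j}(\eta)\,V_{j,-n/2}(\eta)}{D_j}.
\end{equation}
The same formulas hold for $z_n^-$, with $b_n$ in place of $a_n$ and with $n/2$
and $-n/2$ interchanged.
\end{lemma}

\begin{proof}
The bound follows from $|P_\pm|\asymp\omega_n^o\asymp n^2$. The symmetries
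follow from Lemma~\ref{Lsym} and the uniqueness of $\mu_*$ and $G$.

Let $O_d$ denote terms of degree at least $d$ in $\vp$. The function $\mu_*$ and
the diagonal entries of $K$ are invariant under translations. Since $\vp$ has
zero mean, they have no linear terms. Thus $\mu_*$ and $Q_{11}(\mu_*)$ are $O_2$,
while $Q_{12}$, $Q_{21}$ and $G-1$ are $O_1$. It follows that
$$
\wt Q_{12}=Q_{12}(\mu_*)+O_3=K_{12}(0,\vp)+O_3.
$$
At $\mu=0$ we have $X_{11},X_{22}=O_2$, and so $(X^2)_{12}=O_3$. By
\eqref{sys}, the second component of $W_j$, $j\in\Lambda$, equals
$V_{j,-n/2}(\eta)/D_j+O_2$. The second component of \eqref{res} with the upper
sign now gives
$$
-P_+K_{12}=2\eta p_n+q_n+\sum_{j\in\Lambda}
\frac{V_{n/2,j}(\eta)V_{j,-n/2}(\eta)}{D_j}+O_3.
$$
Finally, $4\sqrt3(2\eta p_n+q_n)=v_n+\kappa_nu_n$. The entry $\wt Q_{21}$ is
treated in the same way.
\end{proof}

\subsection{Estimates}
By \eqref{norms}, for small $r$ every $\vp\in\cB_r$ satisfies
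$|\vp|_n\le R_n/4$ for all $n$. Put $\Psi(\vp)=(z_n^+,z_n^-)_{n\in\Z_0}$.

\begin{lemma}\label{Lest}
Let $r$ be small and let $\vp\in\cB_r$. Then
\begin{gather}
\|\Psi(\vp)-\vp\|_{s+1/4}\le C_s\|\vp\|_{-1/2}\|\vp\|_s,
\qquad s\ge-\tfrac12,\label{tame}\\
\|d\Psi(\vp)h\|_{1/2}\lesssim\|h\|_{1/2}.\label{dual}
\end{gather}
The map $\Psi$ is biholomorphic near zero in $\cH^{-1/2}$, and it has the
property i) of Theorem~\ref{T1}.
\end{lemma}

\begin{proof}
It suffices to estimate $z_n^+$. Cauchy's estimate gives
$|z_n^{(d)}(\vp)|\lesssim R_n(|\vp|_n/R_n)^d$. Applying it once more, on the
circle $\vp+th$ with $|t|=|\vp|_n/|h|_n$, we get
\begin{equation}\label{cau}
|dz_n^{(d)}(\vp)h|\lesssim(2|\vp|_n/R_n)^{d-1}|h|_n.
\end{equation}

Let $\vp=\vp'+\vp''$, where $\vp'$ contains the modes $|k|<|n|/d$. The function
$y\mapsto z_n^{(d)}(\tau_y\vp')$ is a trigonometric polynomial of degree less
than $|n|$, and it is proportional to $e^{iny}$. Hence $z_n^{(d)}(\vp')=0$. Put
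$\sigma=s+\frac12$ and $\vp^\sigma=(|k|^\sigma a_k,|k|^\sigma b_k)_k$.
Integrating \eqref{cau} along the segment from $\vp'$ to $\vp$ we obtain
$$
|z_n^{(d)}(\vp)|\lesssim(2|\vp|_n/R_n)^{d-1}(d/|n|)^\sigma|\vp^\sigma|_n.
$$
Sum over $d\ge2$ and use the first estimate in \eqref{norms}:
$$
|z_n^+-a_n|\le C_s\|\vp\|_{-1/2}\,|n|^{-\sigma-3/8}|\vp^\sigma|_n.
$$
The last estimate in \eqref{norms}, applied to $\vp^\sigma$, gives \eqref{tame}.

We prove \eqref{dual}. By \eqref{cau} and \eqref{norms}, the terms with $d\ge3$
contribute to $\|d\Psi(\vp)h\|_{1/2}^2$ at most a constant times
$$
\sum_n|n|^{1-7/2}|\vp|_n^4|h|_n^2
\lesssim\|\vp\|_{-1/2}^2\|h\|_0^2\sum_n|n|^{-3/2}|\vp|_n^2\lesssim\|h\|_0^2.
$$
Let $\wt U$ be the sequence $U$ formed from $h$. From \eqref{quad} and
$\ell_j^2/|D_j|\lesssim g_j$ we get
$$
|n|\,|dz_n^{(2)}(\vp)h|\lesssim\sum_k\frac{\wt U_k}{\jb k}U_{n-k}
+\sum_k\wt U_k\frac{U_{n-k}}{\jb{n-k}}.
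$$
We have to bound both sums in $\ell^2$ with the weight $\jb n^{-1/2}$. For the
first one, use $\jb n^{-1/2}\le\jb k^{1/2}\jb{n-k}^{-1/2}$, Young's inequality
and $\sum\jb k^{-1/2}\wt U_k\lesssim\|h\|_{1/2}$. For the second one, H\"older's
inequality bounds the $\ell^{4/3}$ norms of $\wt U_k$ and $U_k/\jb k$ by
$\|h\|_{1/2}$ and $\|\vp\|_{-1/2}$, and $\ell^{4/3}*\ell^{4/3}\subset\ell^2$.
This proves \eqref{dual}.

By \eqref{tame}, $\Psi$ is holomorphic in each $\cH^s$ and
$d\Psi(0)=\mathrm{id}$. So it is invertible near zero in $\cH^{-1/2}$. Let
$z=\Psi(\vp)\in\cH^s$. Using $\vp=z-(\Psi(\vp)-\vp)$ and \eqref{tame} finitely
many times, and gaining $\frac14$ each time, we obtain
$\|\vp\|_s\le C_s\|z\|_s$. Thus the inverse is locally bounded in $\cH^s$, and
so it is holomorphic there.
\end{proof}

\section{Poisson brackets and time evolution}\label{S5}

\subsection{Commutation relations}
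For a function $F$ let $X_F=(i\pa F/\pa b_k,-i\pa F/\pa a_k)_k$. Then
$\{G,F\}=dG(X_F)$ and $\Omega(X_F,\cdot)=dF$. Let $\rho\vp(x)=\vp(-x)$. This
involution interchanges $a_n$ and $b_n$, so $\rho^*\Omega=-\Omega$.

\begin{lemma}\label{Lcomm}
On $\cB_r$ we have $J_n\circ\rho=J_n$ and $\{J_n,J_m\}=0$ for all $n,m$.
\end{lemma}

\begin{proof}
Both identities are continuous in $\vp\in\cB_r$, so we may assume that $\vp$ is
smooth. The transposed operator $L^t=-\pa^3+\frac c4\pa-p\pa-\pa p+q$ satisfies
$$
\wt yLy-yL^t\wt y=[\wt y,y]',\qquad
[\wt y,y]=(\wt yy)''-3\wt y'y'+\Big(2p-\frac c4\Big)\wt yy.
$$
The form $[\wt y,y]$ is a non-degenerate, shift invariant pairing between the
solutions of $L^t\wt y=\lambda\wt y$ and those of $Ly=\lambda y$. Hence the
multipliers of $L^t$ are reciprocal to those of $L$. The reflection $x\to-x$
transforms $L^t(\vp)$ into $L(\rho\vp)$ and inverts the multipliers again. So
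$\vp$ and $\rho\vp$ have the same multipliers. By Lemma~\ref{Lsym}~iii) and
\eqref{J}, we get $J_n\circ\rho=J_n$.

Since $\Delta'(\mu_*)=0$, the differential $dJ_n$ is a multiple of
$d_\vp\Delta(\mu,\vp)$ at $\mu=\mu_*$. By Cauchy's formula it is an integral,
over the circle $|\mu|=\delta_2$, of multiples of $d\xi_1-d\xi_2$. On this
circle all multipliers are simple. Let $y$ be the Floquet solution
corresponding to $\xi=\xi_1$ or $\xi_2$. Let $\wt y$ be the solution of
$L^t\wt y=\lambda\wt y$ with the reciprocal multiplier, so that
$[\wt y,y]\ne0$. Vary the equation $Ly=\lambda y$, multiply by $\wt y$ and
integrate over $[0,2\pi]$. This gives
$$
-[\wt y,y]\,\delta\xi
=\av\big((\wt yy'-\wt y'y)\,\delta p+\wt yy\,\delta q\big)dx.
$$

Let $(w,\wt w)$ be another such pair, at a point $\lambda'\ne\lambda$. By
\eqref{br} and an integration by parts, the bracket of the two exponents is a
multiple of
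\begin{equation}\label{int}
\int_0^{2\pi}\big(\wt yy'\wt w'w-\wt y'y\wt ww'\big)dx.
\end{equation}
Put $f=\wt yw$ and $g=\wt wy$. Then $[\wt y,w]'=(\lambda'-\lambda)f$ and
$[\wt w,y]'=(\lambda-\lambda')g$. Hence
$$
\frac{\big([\wt y,w][\wt w,y]\big)'}{\lambda'-\lambda}
=(fg'-f'g)'-3\big(\wt yy'\wt w'w-\wt y'y\wt ww'\big).
$$
The functions $[\wt y,w][\wt w,y]$ and $fg'-f'g$ are periodic, so \eqref{int}
vanishes. In the double integral for $\{J_n,J_m\}$ the set $\lambda=\lambda'$
has measure zero. Thus $\{J_n,J_m\}=0$.
\end{proof}

\subsection{Time derivatives}
The field $X_H$ is not defined on $\cH^{-1/2}$, because it contains $u^2$.
Nevertheless, the following holds.

\begin{lemma}\label{Ltime}
For smooth $\vp\in\cB_r$ we have $\{J_n,H\}=0$. The functions $\{z_n^\pm,H\}$
extend holomorphically from smooth $\vp$ to $\cB_r$.
\end{lemma}

\begin{proof}
Let $\vp$ be smooth, and let a dot denote the derivative in the direction
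$X_H(\vp)$. Since $\dot L=\cA L-L\cA$, the row $Z=\dot Y-\cA Y$ solves
$LZ=\lambda Z$. By \eqref{mon},
\begin{equation}\label{Zmon}
Z(x+2\pi)=(-1)^n\big(Z(x)e^{2\pi K}+Y(x)(e^{2\pi K})^{\displaystyle\cdot}\big).
\end{equation}
The third multiplier is not an eigenvalue of $(-1)^ne^{2\pi K}$. So
\eqref{Zmon} shows that $Z$ has no component along the third Floquet solution.
Thus $Z=Y\Gamma$ with a constant matrix $\Gamma$. Now \eqref{Zmon} gives
$(e^{2\pi K})^{\displaystyle\cdot}=e^{2\pi K}\Gamma-\Gamma e^{2\pi K}$, and hence
\begin{equation}\label{Kdot}
\dot K=K\Gamma-\Gamma K.
\end{equation}
Therefore $\dot\Delta=0$ and $\dot J_n=0$.

By \eqref{Kdot}, the identity $Z=Y\Gamma$ becomes
$\dot W-W\Gamma=(\cA Y)e^{-xK}$. The coefficients $W_{\pm n/2}$ are constant, so
$$
e_\pm\Gamma=-\sqrt3\Big(e_\pm\big(K\pm\tfrac{in}2\big)^2
+\frac13\sum_ku_{\pm n/2-k}W_k\Big).
$$
By Lemma~\ref{Lsums} and Theorem~\ref{Tfact}, the right side is bounded and
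holomorphic in the whole domain \eqref{dom}. So the same is true of the right
side of \eqref{Kdot}. By their definition, $z_n^\pm$ depend holomorphically on
$K(\cdot,\vp)$, regarded as a bounded holomorphic function in the disc
$|\mu|<\delta_0$. The chain rule completes the proof.
\end{proof}

\section{Canonical coordinates}\label{S6}

In this section we use $z=\Psi(\vp)$ as coordinates on a ball $\cB_r$, and we
carry $\Omega$, $\rho$ and the vector fields over to them. The radius $r$ will
be decreased finitely many times, and $\|z\|$ means $\|z\|_{-1/2}$. For a real
sequence $\theta$ put
$$
T_\theta z=(e^{i\theta_n}z_n^+,\,e^{-i\theta_n}z_n^-)_n.
$$
Let $d\theta$ be the product probability measure on $[-\pi,\pi]^{\Z_0}$.
Infinite matrices with the norm $\|B\|=\sup_n\sum_m|B_{nm}|$ form a Banach
algebra.

\subsection{Two division arguments}
Let $f$ be holomorphic on $\cB_r$, let $|f|\le Mr|n|^{1/2}$, and let $f=0$ for
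$z_n^+=0$. Then $f/z_n^+$ is holomorphic, and
\begin{equation}\label{div}
|f/z_n^+|\le2M\quad\text{on }\cB_{r/2}.
\end{equation}
To see this, fix the other coordinates and apply the maximum principle in the
disc $|z_n^+|\le\frac r2|n|^{1/2}$. The same holds for $z_n^-$.

\begin{lemma}\label{LB}
There are holomorphic functions $B_{nm}$ and $f_n$ on $\cB_r$, real at real
points, such that
\begin{gather}
\{z_n^\pm,J_m\}=\pm iB_{nm}z_n^\pm,\qquad \|B(z)-1\|\lesssim\|z\|,\label{B}\\
z_n^+\circ\rho=z_n^-e^{if_n},\qquad |f_n(z)|\lesssim\|z\|.\label{f}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{dual} and the Cauchy--Schwarz inequality,
$$
\sum_m|dJ_m(\vp)h|\le\|\Psi(\vp)\|_{-1/2}\|d\Psi(\vp)h\|_{1/2}
\lesssim\|\vp\|_{-1/2}\|h\|_{1/2}.
$$
By duality, for each finite complex sequence with $|t_m|\le1$ the field
$\sum t_mX_{J_m}$ has norm $O(\|\vp\|_{-1/2})$ in $\cH^{-1/2}$. Since $d\Psi$ is
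bounded on $\cH^{-1/2}$, we get
\begin{equation}\label{rows}
\Big|\sum_mt_m\{z_n^+,J_m\}\Big|\lesssim r|n|^{1/2}.
\end{equation}
Lemma~\ref{Lcomm} gives $z_n^-\{z_n^+,J_m\}+z_n^+\{z_n^-,J_m\}=0$. So
$\{z_n^+,J_m\}$ vanishes for $z_n^+=0$, and the identities in \eqref{B} hold
with holomorphic $B_{nm}$. By \eqref{div} and \eqref{rows}, the sums
$\sum_mt_mB_{nm}$ are bounded uniformly in $n$ and $t$. Since $J_m=a_mb_m+O_3$,
we have $B(0)=1$. The Schwarz lemma gives the estimate in \eqref{B}. The fields
$X_{J_m}$ are real, so $B$ is real at real points.

The product $(z_n^+\circ\rho)(z_n^-\circ\rho)=J_n$ vanishes on the connected set
$\{z_n^-=0\}$. Hence one of the factors vanishes there identically. It is not
the second factor, whose linear part is $z_n^+$. By \eqref{div} the quotient
$(z_n^+\circ\rho)/z_n^-$ is bounded uniformly in $n$, and it equals $1$ at the
origin. The Schwarz lemma gives \eqref{f}. At real points both
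$z_n^+\circ\rho$ and $z_n^-$ have modulus $\sqrt{J_n}$, so $f_n$ is real.
\end{proof}

\subsection{Actions and angles}
Define the matrices
$$
A=B^{-1},\qquad \widehat A(z)=\int A(T_\theta z)\,d\theta.
$$
Both are $1+O(\|z\|)$. Let $z^{[n,t]}$ be the point obtained from $z$ by
multiplying $z_n^\pm$ by $\sqrt t$. Put
\begin{gather}
\Sigma_m(z)=-\int\!\!\int_0^1\sum_n(A-\widehat A)_{mn}(T_{t\theta}z)\,
\theta_n\,dt\,d\theta,\qquad
\beta_n=\sum_m(\widehat A^{-1})_{nm}\Sigma_m,\label{beta}\\
\gamma_n(z)=\frac12\log\int_0^1\widehat A_{nn}(z^{[n,t]})\,dt,\qquad
\psi_n=\frac12(\beta_n-\beta_n\circ\rho-f_n).\label{gam}
\end{gather}
All these functions are holomorphic, are real at real points, and are
$O(\|z\|)$ uniformly in the index. Finally, define
\begin{equation}\label{zeta}
\zeta_n^\pm=z_n^\pm e^{\gamma_n\pm i\psi_n},\qquad I_n=\zeta_n^+\zeta_n^-.
\end{equation}

Let $M_N$ be the set of real $z\in\cB_r$ with $z_n^\pm=0$ for $|n|>N$. By
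Lemma~\ref{Lest} it is a finite-dimensional analytic submanifold of each
$\cH^s_\R$. So $\Omega$ restricts to a closed analytic two-form on it. The set
$M_N$ is invariant under $\rho$, and by \eqref{B} all fields $X_{J_m}$ are
tangent to it.

\begin{lemma}\label{Lcan}
On $M_N$ we have $\Omega=-i\sum_{|n|\le N}d\zeta_n^+\wedge d\zeta_n^-$.
\end{lemma}

\begin{proof}
If $|m|>N$, then $dJ_m=0$ at the points of $M_N$. So $B_{nm}=0$ on $M_N$ for
$|n|\le N<|m|$. Matrices with this property form a closed subalgebra. Hence
$A$, $\widehat A$ and $\widehat A^{-1}$ have it too. Thus, on $M_N$, the
definitions \eqref{beta}, \eqref{gam} with indices of modulus at most $N$
involve only such indices. Below all indices are in this range.

On the dense set where all $J_n>0$ write $z_n^\pm=\sqrt{J_n}e^{\pm i\vt_n}$. By
\eqref{B} we have $X_{J_m}=\sum_nB_{nm}\pa_{\vt_n}$, that is,
$\pa_{\vt_n}=\sum_mA_{mn}X_{J_m}$. Therefore
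\begin{equation}\label{contr}
\Omega(\pa_{\vt_n},\cdot)=\sum_mA_{mn}\,dJ_m,
\end{equation}
and so
\begin{equation}\label{Om}
\Omega=\sum_{m,n}A_{mn}\,d\vt_n\wedge dJ_m+\sum_{m<k}F_{mk}\,dJ_m\wedge dJ_k
\end{equation}
with some functions $F_{mk}$. The identity $d\Omega=0$ gives
\begin{equation}\label{closed}
\pa_{\vt_k}A_{mn}=\pa_{\vt_n}A_{mk},\qquad
\pa_{J_k}\widehat A_{mn}=\pa_{J_m}\widehat A_{kn}.
\end{equation}
The second relation is obtained by averaging over $\vt$. Note that
$\widehat A$ is analytic in $z$ and invariant under rotations. So it is
analytic in $J$ up to the faces $J_n=0$.

{\it Actions.} The field $\pa_{\vt_n}$ extends smoothly to $J_n=0$ and vanishes
there. By \eqref{contr}, $A_{mn}=0$ for $J_n=0$ and $m\ne n$. The same is then
true of $\widehat A_{mn}$. By \eqref{gam} and \eqref{zeta} we have
$I_n=\int_0^{J_n}\widehat A_{nn}\,dJ_n$. The second relation in \eqref{closed}
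now yields
\begin{equation}\label{dI}
dI_n=\sum_m\widehat A_{mn}\,dJ_m.
\end{equation}

{\it Angles.} By the first relation in \eqref{closed}, the form
$\sum_n(A-\widehat A)_{mn}d\vt_n$ is closed on each torus $J=\mathrm{const}$.
Its coefficients have zero mean, so it is exact. Integrate it along the path
$T_{t\theta}z$, $0\le t\le1$, and average over $\theta$. This shows that its
primitive with zero mean is $\Sigma_m$. Thus, on each torus,
$$
\sum_nA_{mn}\,d\vt_n=\sum_n\widehat A_{mn}\,d(\vt_n+\beta_n).
$$
Together with \eqref{Om} and \eqref{dI} this gives
$$
\Omega=\sum_nd(\vt_n+\beta_n)\wedge dI_n+\Omega_1,\qquad
\Omega_1=\sum_{m<k}\wt F_{mk}\,dJ_m\wedge dJ_k.
$$

{\it The remainder.} The form $\Omega_1$ is closed, so the functions
$\wt F_{mk}$ depend only on $J$. Since $\rho$ preserves $J$, it preserves
$\Omega_1$ and all $I_n$. By \eqref{f} we have $\vt_n\circ\rho=-\vt_n+f_n$
modulo $2\pi$. Hence
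$$
\Omega=\frac12(\Omega-\rho^*\Omega)=\sum_nd(\vt_n+\psi_n)\wedge dI_n.
$$
This is the required identity, because
$\zeta_n^\pm=\sqrt{I_n}\,e^{\pm i(\vt_n+\psi_n)}$. It extends to the whole of
$M_N$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
i) The map $z\mapsto\zeta$ given by \eqref{zeta} is holomorphic on $\cB_r$ and
real, and $\|\zeta-z\|\lesssim\|z\|^2$. So it is biholomorphic near zero. Since
$|\zeta_n^\pm|\asymp|z_n^\pm|$, this map and its inverse change each norm
$\|\cdot\|_s$ at most by a constant factor. Hence they are holomorphic in each
$\cH^s$. Let $\Phi$ be the composition of this map with $\Psi$, and let $\cU$
be the preimage of a small ball, which we again call $\cB_r$. Then
Lemma~\ref{Lest} gives i).

ii) In the coordinates $\zeta$ the set $M_N$ is still given by the equations
$\zeta_n^\pm=0$, $|n|>N$. By Lemma~\ref{Lcan}, the forms $(\Phi^{-1})^*\Omega$
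and $\Omega$ agree at finitely supported real points on finitely supported
vectors. By density they agree on $\cB_r\cap\cH^0_\R$, and by analyticity on
$\cB_r\cap\cH^0$. Thus $d\Phi(\vp)$ is a symplectic automorphism of $\cH^0$,
which gives the brackets on $\cU\cap\cH^0$. The gradients of $\zeta_n^\pm$ are
continuous maps from $\cU$ to $\cH^{1/2}$. So the brackets are continuous on
$\cU$, and ii) follows.

iii) By Lemma~\ref{Ltime} we have $dH(X_{J_m})=0$ on $M_N$. The fields
$X_{J_m}$ span the tangent spaces of the tori $J=\mathrm{const}$. By \eqref{dI}
the rotations of $\zeta$, which preserve $I$, preserve these tori. Hence
$H\circ\Phi^{-1}$ is invariant under rotations on each $M_N$. By density it is
invariant on $\cB_r\cap\cH^1_\R$.
\end{proof}

\section{The flow}\label{S7}

\subsection{Frequencies}
On each $M_N$ the Hamiltonian is an analytic function of the actions. Put
$\omega_n=\pa H/\pa I_n$ for $|n|\le N$. This does not depend on $N$, and
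$\omega_n(0)=\omega_n^o$.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\vp\in M_N$ and define $\vp(t)=S_t\vp$ by \eqref{flow}. By
Theorem~\ref{T1}, this is a smooth curve in each $\cH^s$, and
$\Omega(\dot\vp,h)=dH(\vp)h$ for all $h\in\cH^1$. So it solves \eqref{gb}.

We extend $\omega_n$ to $\cB_r$. By Lemma~\ref{Ltime} we have
$z_n^-\{z_n^+,H\}+z_n^+\{z_n^-,H\}=0$. Hence the function
$$
\nu_n=\frac{\{z_n^+,H\}}{iz_n^+}
$$
is holomorphic on $\cU$. By \eqref{zeta}, at the points of $M_N$ with
$\zeta_n^+\ne0$ the difference $\nu_n-\omega_n$ is the time derivative of
$i\gamma_n-\psi_n$. The flow is linear in the angles of $\zeta$, so this
derivative has zero mean over these angles. Therefore
$$
\omega_n(\zeta)=\int\nu_n\big(\Phi^{-1}(T_\theta\zeta)\big)\,d\theta.
$$
The set $\{T_\theta\zeta\}$ is compact. So the right side is holomorphic on
$\cB_r$, and it is the required extension. It is invariant under rotations, and
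it is real at real points by density.

By dominated convergence and Theorem~\ref{T1}~i), the formula \eqref{flow} now
defines a continuous flow on $\cU\cap\cH^s_\R$ for each $s\ge-\frac12$. The
union of the sets $M_N$ is dense. Hence for $s\ge0$ the orbits solve \eqref{gb}
in the sense of distributions. Solutions that are continuous in $\cH^1$ are
unique, by Duhamel's formula and Gronwall's inequality. So $S_t$ is the flow of
\eqref{gb} on smooth data, and a continuous extension of this flow is unique.

The curve $t\mapsto\Phi(S_t\vp)$ is a uniform limit of trigonometric
polynomials in $\cH^s$. It lies in a compact torus, on which $\Phi^{-1}$ is
uniformly continuous. This proves i).

The first estimate in ii) holds because $\|\Phi(S_t\vp)\|_s$ is constant. The
moduli $|z_n^+|=\sqrt{J_n}$ are also constant along the flow. So the second
estimate follows from \eqref{tame}, applied to $\vp$ and to $S_t\vp$.
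\end{proof}

\subsection{Instability below the threshold}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $N$ be large and let $\varepsilon>0$ be small. Define $\vp$ by
$$
a_N=b_N=a_{N+1}=b_{N+1}=\alpha:=\varepsilon\sqrt N,
$$
all other coordinates being zero. Then $\|\vp\|_{-1/2}\le2\varepsilon$ and
$\|\vp\|_s\le C_s\varepsilon N^{s+1/2}$. By \eqref{ab}, as $N\to\infty$ both
$u_{N+1}$ and $u_{-N}$ are asymptotic to $\alpha/\sqrt2$, and both $v_{N+1}$ and
$v_{-N}$ to $N\alpha/\sqrt2$. Only $j=\pm(N+\frac12)$ contribute to
\eqref{quad} with $n=1$. These two terms of the sum are asymptotic to
$$
\frac{\alpha^2}{32N}\cdot\frac{(3^{-1/2}\pm i)^2}{\pm i}.
$$
Hence
$$
\Xi:=z_1^{(2)}(\vp)=\frac{\varepsilon^2}{\sqrt{8\omega_1^o}}\big(1+o(1)\big),
\qquad N\to\infty.
$$

The following estimates are uniform in $N$ and $t$. Let
$\omega=(\omega_n(\Phi(\vp)))_n$. Since $d\Phi(0)=\mathrm{id}$, we have
$S_t\vp=T_{t\omega}\vp+O(\varepsilon^2)$ in $\cH^{-1/2}$. On the four modes of
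$\vp$ the polynomial $z_1^{(2)}$ is a multiple of $a_{N+1}b_N$. Therefore
$$
z_1^+(S_t\vp)=a_1(S_t\vp)+e^{it(\omega_{N+1}-\omega_N)}\,\Xi+O(\varepsilon^3).
$$
On the other hand, $a_1(\vp)=0$, so $z_1^+(\vp)=\Xi+O(\varepsilon^3)$. By
\eqref{zeta} and \eqref{flow} we get
$z_1^+(S_t\vp)=e^{it\omega_1}\Xi+O(\varepsilon^3)$. Thus
\begin{equation}\label{beat}
a_1(S_t\vp)=\big(e^{it\omega_1}-e^{it(\omega_{N+1}-\omega_N)}\big)\Xi
+O(\varepsilon^3).
\end{equation}

Fix a small $\varepsilon_0>0$. The function $\omega_{N+1}-\omega_N-\omega_1$ is
analytic in $\varepsilon$ and, for large $N$, is non-zero at $\varepsilon=0$.
Choose $\varepsilon\in[\varepsilon_0/2,\varepsilon_0]$ at which it is non-zero,
and let $\vp_N$ be the corresponding point. By \eqref{beat} we have
$\sup_t|a_1(S_t\vp_N)|\gtrsim\varepsilon_0^2$ for all large $N$, whereas
$\|\vp_N\|_s\to0$.

Suppose that a homeomorphism as in the statement exists. The preimages of small
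balls centered at zero form a basis of neighborhoods of zero in $\cH^s_\R$, and
smooth solutions cannot leave them. This contradicts the behavior of
$S_t\vp_N$.
\end{proof}

\end{document}
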